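\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Mat{Mat}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\ini{in}
\DeclareMathOperator\Art{Art}
\renewcommand{\phi}{\varphi}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Xfrak}{\mathfrak{X}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\rhobar}{\bar\rho}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\unit}{\mathbf{e}_{11}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
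\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{expl}[theo]{Example}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\begin{document}
\title[Singularities of local Galois deformation rings]{On the singularities of local Galois deformation rings\\ and of the stack of $(\phi,\Gamma)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the stack of $(\phi,\Gamma)$-modules over the Robba ring has rational singularities, in every rank and for every $p$-adic field $K$.
For $K\neq\Q_2,\Q_3$ we prove that the irreducible components of the framed deformation ring of any mod $p$ representation of $G_K$ have strongly $F$-regular special fibers, and we describe their tangent cones at semisimple representations.
\end{abstract}
\maketitle

\section{Introduction}
The deformations of a representation of the absolute Galois group $G_K$ of a $p$-adic field are governed by the cohomology of the adjoint representation: $H^1$ provides generators for the deformation ring and $H^2$ provides relations (cf. \cite{Ma}). By Tate duality, singularities arise from non-zero maps of the representation to its cyclotomic twist.

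B\"ockle, Iyengar and Pa\v{s}k\=unas show in \cite{BIP} that the framed deformation ring of a mod $p$ representation is a complete intersection, and that its irreducible components and their special fibers are normal. Groups other than $\GL_n$ are treated in \cite{PQ}. In characteristic zero, Galois representations are points of a larger moduli space, the stack $\Xfrak_n$ of $(\phi,\Gamma)$-modules of rank $n$ over the Robba ring, also called the \emph{analytic Emerton--Gee stack}. Mikami \cite{Mi} recently proved the conjecture of \cite{EGH} that $\Xfrak_n$ is a rigid analytic Artin stack which is normal and a local complete intersection.

In these works normality comes from Serre's criterion and a bound on the dimension of the singular locus. This leaves open whether the singularities are rational, and whether the corresponding property holds modulo $p$. We answer the first question in general, and the second one for all fields $K$ but two.

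Let $K$ be a finite extension of $\Q_p$ and let $n\geq 1$.
\begin{theo}\label{main1}
The stack $\Xfrak_n$ has rational singularities. Equivalently, the versal deformation ring of every $(\phi,\Gamma_K)$-module over the Robba ring has rational singularities.
\end{theo}
Let $\Ocal$ be the ring of integers in a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$. For a continuous representation $\rhobar:G_K\to\GL_n(k)$ we denote by $R^\square_{\rhobar}$ the framed deformation ring and by $R^{\rm ps}_{\rhobar}$ the deformation ring of the associated pseudo-character.
\begin{cor}\label{maincor}
The rings $R^\square_{\rhobar}[1/p]$ and $R^{\rm ps}_{\rhobar}[1/p]$ have rational singularities.
\end{cor}
For a character $\chi:\mu_{p^\infty}(K)\to\Ocal^\times$ let $R^{\square,\chi}_{\rhobar}$ be the quotient of $R^\square_{\rhobar}$ over which the determinant, composed with the Artin map, restricts to $\chi$. By \cite[Theorem 1.2]{BIP} these quotients are the irreducible components.
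\begin{theo}\label{main2}
Assume $K\neq\Q_2,\Q_3$. Then $R^{\square,\chi}_{\rhobar}/\varpi$ is strongly $F$-regular, for all $\rhobar$ and all $\chi$.
\end{theo}
At semisimple points there is a more precise result.
\begin{theo}\label{main3}
Assume that $K\neq \Q_2,\Q_3$ and that $\rhobar$ is semisimple. Then the tangent cone of $R^{\square,\chi}_{\rhobar}/\varpi$ is a strongly $F$-regular complete intersection of quadrics. If $\mu_p\not\subset K$, it is the scheme
\[\{\alpha\in Z^1(G_K,\ad\rhobar)\mid \alpha\cup\alpha=0\ \text{in}\ H^2(G_K,\ad\rhobar)\},\]
and the Hilbert--Samuel multiplicity is $2^h$, where $h=\dim\Hom_{G_K}(\rhobar,\rhobar(1))$.
\end{theo}
Theorem \ref{main3} fails for $K=\Q_3$, and it fails without semisimplicity (Examples \ref{exQ3} and \ref{exnonss}). We do not know whether Theorem \ref{main2} holds for $\Q_2$ and $\Q_3$.

Rationality and strong $F$-regularity are open conditions in families. Hence it is enough to treat direct sums of irreducible objects. For these we use Tate duality to find a subspace of $H^1$ on which the cup product is a graded or twisted form of the matrix equation $[M,X]+[N,Y]=0$. We split this system of quadrics by Frobenius, using an explicit term order. The proofs of the theorems take from \cite{BIP} and \cite{Mi} only the existence of the moduli spaces, not the dimension estimates.

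For $n=2$ and $p>2$, the initial terms of the relations and their connection with the cup product were studied by B\"ockle and Juschka \cite{BJ}. In characteristic zero, Aizenbud and Avni \cite{AA} used degenerations to prove that a sum of sufficiently many commutators defines a variety with rational singularities. Budur \cite{Bu} showed by means of jet schemes that two commutators suffice, and Vernet \cite{Ve} extended this to totally negative quivers. Our term order combines linear weights, of the kind used by Knutson \cite{Kn} for the commuting variety, with the quadratic weights of Strassen's degeneration of matrix multiplication \cite{St}.

\noindent The paper is organized in the following way.\\
Section 2 collects the tools from commutative algebra and deformation theory.\\
Section 3 treats the system of quadrics.\\
Section 4 deals with $(\phi,\Gamma)$-modules and proves Theorem \ref{main1} and Corollary \ref{maincor}.\\
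Section 5 deals with mod $p$ representations and proves Theorems \ref{main2} and \ref{main3}.

\section{Preliminaries}
We write $d=[K:\Q_p]$, and $\omega$ for the mod $p$ cyclotomic character. The symbol $\unit$ denotes a matrix, of any size, whose only non-zero entry is a $1$ in position $(1,1)$.

\subsection{Good sequences}
Let $\kappa$ be a perfect field and $S=\kappa[[x_1,\dots,x_r]]$, with maximal ideal $\mfrak$. In characteristic $p$ the letter $q$ denotes a power of $p$. A reduced $F$-finite ring $R$ is \emph{strongly $F$-regular} if for every non-zero divisor $\Delta$ the $R$-linear map $R\to R^{1/q}$, $1\mapsto\Delta^{1/q}$, splits for some $q$, see \cite{HH}.

Strong $F$-regularity of $F$-finite rings and rationality of the singularities of excellent $\Q$-algebras share the following standard properties. They imply normality and define open subsets of the spectrum. They are not affected by completing a local ring, by adjoining variables, or by a finite extension of the perfect ground field.

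\begin{defn}
A sequence $f=(f_1,\dots,f_h)$ in $\mfrak$ is \emph{good} if it is a regular sequence and $S/(f)$ is strongly $F$-regular (in characteristic $p$), resp. has rational singularities (in characteristic $0$).
\end{defn}
If a sequence of forms is good, then the affine cone it defines has the property in question everywhere, since the locus where it fails is a closed cone missing the vertex.

\begin{lem}\label{good}
{\rm (i)} If the lowest degree forms $f_j^\ast$ of the $f_j$ are a good sequence, then $f$ is good and $\gr(S/(f))=\kappa[x]/(f^\ast)$.\\
{\rm (ii)} A subsequence of a good sequence is good.\\
{\rm (iii)} If the pullback of $f$ along a linear map $\kappa^{r'}\to\kappa^r$ is good, then $f$ is good.\\
In characteristic $p$ we have in addition:\\
{\rm (iv)} Let the $f_j$ be forms and assign integer weights to the variables. If the parts of highest weight of the $f_j$ are a good sequence, then $f$ is good.\\
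{\rm (v)} A union of good sequences in disjoint sets of variables is good.
\end{lem}
\begin{proof}
If $f^\ast$ is a regular sequence, it is well known that $f$ is one, and that $f^\ast$ cuts out the tangent cone. Further (iii) follows from (ii): we may assume that the linear map is injective, and then $f$ together with a basis of the linear equations of its image is a good sequence.

Assume that the characteristic is $p$. Let $a_q(f)$ be the rank of multiplication by $(f_1\cdots f_h)^{q-1}$ on $S/\mfrak^{[q]}$. We claim that
\begin{equation}\label{sig}
f\ \text{is good}\iff \liminf_{q\to\infty}\, a_q(f)/q^{r-h}>0.
\end{equation}
If $f$ lies in a prime $\pfrak$ of height less than $h$, then $(f_1\cdots f_h)^{q-1}\in\pfrak^{[q]}S_\pfrak\cap S=\pfrak^{[q]}$, and $a_q(f)=0$. Otherwise $f$ is a regular sequence, and by Fedder's lemma \cite{Fe} the number $a_q(f)$ is the largest rank of a free summand of $R^{1/q}$, where $R=S/(f)$. Now (\ref{sig}) is the theorem of \cite{AL} that strong $F$-regularity is equivalent to positivity of the $F$-signature.

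The rank of a filtered map is at least the rank of the associated graded map, which gives (i) and (iv). Ranks multiply in tensor products, which gives (v). Finally $f_h$ acts on the image of $(f_1\cdots f_{h-1})^{q-1}$ with $f_h^q=0$, and it has $a_q(f)$ Jordan blocks of size $q$. Hence $a_q(f_1,\dots,f_{h-1})\geq q\,a_q(f)$, which gives (ii).

In characteristic $0$, an excellent local ring has rational singularities if its quotient by a non-zero divisor in the maximal ideal does (Elkik \cite{El}; see \cite{Mu} for this generality). This is (ii). For (i) we apply it to the extended Rees algebra $R'\subset R[s^{\pm1}]$ of the maximal ideal of $R=S/(f)$, which satisfies $R'/s=\gr R$. The local ring of $R'$ at its homogeneous maximal ideal has rational singularities. Hence so does its localization $R[s]_{\mfrak R[s]}$, and by faithfully flat descent so does $R$.
\end{proof}

The next lemma is the usual way of applying the criterion of Glassbrenner \cite{Gl}.
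\begin{lem}\label{crit}
Let $\kappa$ be of characteristic $p$ and let $f_1,\dots,f_h,\Delta$ be non-zero forms. Assume that for some term order the monomial $\prod_j\ini(f_j)$ is squarefree and prime to $\ini(\Delta)$. If $\kappa[x][1/\Delta]/(f)$ is strongly $F$-regular, then $f$ is good.
\end{lem}
\begin{proof}
As the initial terms are pairwise coprime, $f$ is a regular sequence and $\Delta$ is a non-zero divisor in $R=\kappa[x]_{(x)}/(f)$. For $q>\deg\Delta$ the initial term of $\Delta(f_1\cdots f_h)^{q-1}$ is not in $\mfrak^{[q]}$. By Fedder's lemma the map $R\to R^{1/q}$, $1\mapsto\Delta^{1/q}$, splits. By \cite[Theorem 3.3]{HH} it suffices to have such a splitting for one $\Delta$ with $R[1/\Delta]$ strongly $F$-regular.
\end{proof}
For example $x_1x_2+x_3x_4$ is good: take the initial term $x_1x_2$ and $\Delta=x_3$.

\subsection{Duality and deformations}
We use two kinds of objects $D$: continuous representations of $G_K$ over $\kappa=k$, and $(\phi,\Gamma_K)$-modules over the Robba ring with coefficients in a finite extension $\kappa=L$ of $\Q_p$. We put $\Ext^i(D,D')=H^i(D^\vee\otimes D')$. We write cup products as compositions and do not distinguish a class from its Tate twists.

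By the theorems of Tate, resp. Liu \cite{Liu}, the cohomology is finite dimensional and
\begin{equation}\label{euler}
h^1(D)=h^0(D)+h^2(D)+d\cdot{\rm rk}\,D.
\end{equation}
Moreover let $\Tr:\Ext^2(D,D(1))\to\kappa$ be the map induced by the trace. For $e\in\Ext^i(D,D')$ and $e'\in\Ext^{2-i}(D',D(1))$, the pairing $\Tr(e'e)$ is perfect, and graded commutativity gives
\begin{equation}\label{cyc}
\Tr(ee')=(-1)^i\Tr(e'e).
\end{equation}

Let $R_D$ be the hull of the deformation functor of $D$ on Artinian local $\kappa$-algebras, and let $S$ be the ring of formal power series on $\Ext^1(D,D)$. Note that $R^\square_{\rhobar}/\varpi$ is a power series ring over $R_{\rhobar}$.
\begin{lem}\label{hull}
Fix a basis of $\Ext^2(D,D)$, with $h$ elements. Then $R_D=S/(f_1,\dots,f_h)$, where $f_j\in\mfrak^2$ and the quadratic terms of the $f_j$ are the coordinates of the map
\[\Ext^1(D,D)\longrightarrow\Ext^2(D,D),\qquad\alpha\longmapsto\alpha^2.\]
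\end{lem}
\begin{proof}
This is standard. Write $R_D=S/J$ with $J\subset\mfrak^2$. The obstruction to lifting the versal deformation to $S/\mfrak J$ defines a surjection $\Ext^2(D,D)^\ast\to J/\mfrak J$, as in \cite[1.6]{Ma}. By functoriality its composite with $J/\mfrak J\to\mfrak^2/\mfrak^3$ is the obstruction to lifting the universal first order deformation to $S/\mfrak^3$. Up to sign this is the cup square of the universal cocycle.
\end{proof}

\section{A system of quadrics}\label{secquad}
Let $Q$ be a finite quiver which is an oriented path or an oriented cycle. A loop counts as a cycle of length $1$. We write the arrows as $i\to i^+$. For every vertex $i$ we fix an integer $m_i\geq1$, a generic \emph{upper triangular} matrix $X^i$ and a generic matrix $Y^i$, both of size $m_i\times m_i$. For every arrow we fix generic matrices $M^i,N^i$ of size $m_{i^+}\times m_i$ and scalars $\lambda_i,\lambda_i'\in\kappa^\times$. Put
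\begin{equation}\label{model}
F^i=M^iX^i-\lambda_iX^{i^+}M^i+N^iY^i-\lambda'_iY^{i^+}N^i.
\end{equation}

We give the variables weights in $\Q^3$, ordered lexicographically. The weights do not depend on $i$:
\begin{align*}
w(M_{ab})&=(-a,\ 0,\ -2ab), & w(X_{ab})&=(b,\ 0,\ 2ab-a^2),\\
w(N_{ab})&=(-b,\ 0,\ -2ab-b/2), & w(Y_{ab})&=(a,\ 1,\ 2ab-(b-1)^2).
\end{align*}
\begin{lem}\label{initial}
For $(a,b)\neq(1,1)$ the entry $F^i_{ab}$ has a unique monomial of highest weight, namely
\[M^i_{a,b-a}X^i_{b-a,b}\quad\text{if}\ a<b,\qquad\qquad Y^{i^+}_{a,a-b+1}N^i_{a-b+1,b}\quad\text{if}\ a\geq b.\]
These monomials are pairwise coprime, and they involve none of the variables $X^j_{cc}$, $Y^j_{11}$, $N^j_{11}$. The part of highest weight of $F^i_{11}$ is $N^i_{11}(Y^i_{11}-\lambda'_iY^{i^+}_{11})$, provided that this is non-zero.
\end{lem}
\begin{proof}
The terms of $F_{ab}$ have the weights
\begin{align*}
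w(M_{ac}X_{cb})&=(b-a,\ 0,\ 2c(b-a)-c^2),\\
w(X_{ac}M_{cb})&=(0,\ 0,\ \ast),\\
w(Y_{ac}N_{cb})&=(a-b,\ 1,\ 2c(a-b)-(c-1)^2-b/2),\\
w(N_{ac}Y_{cb})&=(0,\ 1,\ 2c(b-a)-(b-1)^2-c/2).
\end{align*}
If $a<b$, the first line dominates, with its maximum only at $c=b-a$. This term occurs because $1\leq b-a<b$. If $a>b$, the third line dominates, with its maximum only at $c=a-b+1\leq a$. If $a=b$, the last two lines dominate. Both have their maximum only at $c=1$, where the last coordinates are $-a/2$ and $-(a-1)^2-1/2$. The first number is larger for $a\geq2$, and the two agree for $a=1$.

Each variable in one of the displayed monomials determines $(i,a,b)$, since $i\mapsto i^+$ is injective. Hence the monomials are pairwise coprime. The entries of $X^j$ which occur lie strictly above the diagonal, and $Y^j_{11}$, $N^j_{11}$ could only occur for $a=b=1$.
\end{proof}

\begin{prop}\label{quadrics}
Let $\kappa$ be of characteristic $p$. The following sequences are good.\\
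{\rm (i)} The entries of all $F^i$, if $Q$ is a path.\\
{\rm (ii)} The entries of all $F^i$, if $Q$ is a cycle of length at least $2$ and the product $zz'$ of two new variables is added to $F^i_{11}$ for one arrow.\\
{\rm (iii)} The entries of $F$, if $Q$ is a loop, $\lambda\neq1$ and $\lambda'\neq1$.\\
{\rm (iv)} The entries $F_{ab}$ with $(a,b)\neq(1,1)$ together with $\tr N$, if $Q$ is a loop and $\lambda=\lambda'=1$.
\end{prop}
\begin{proof}
We order monomials by degree, then by weight, and then lexicographically for some order of the variables.

(i)--(iii) In case (ii) put $w(z)=w(z')=(1,0,0)$, so that the modified entry has initial term $zz'$. The remaining arrows form a path. So in (i) and (ii) we can order the variables such that $Y^{i^+}_{11}>Y^i_{11}$ for all unmodified arrows. Then $\ini(F^i_{11})=Y^{i^+}_{11}N^i_{11}$ for these arrows. The same holds in (iii), as $\lambda'\neq1$. By Lemma \ref{initial} the product of all initial terms is squarefree and involves no $X^j_{cc}$. Now put
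\[\Delta=\prod_{i\to i^+}\ \prod_{a,b}\,\big(X^i_{bb}-\lambda_iX^{i^+}_{aa}\big).\]
This is a non-zero form in the $X^j_{cc}$. It is the product of the determinants of the linear maps $M^i\mapsto M^iX^i-\lambda_iX^{i^+}M^i$. Where $\Delta\neq0$ the equations can be solved uniquely for the $M^i$, so they define a smooth scheme. Lemma \ref{crit} applies.

(iv) We have $\ini(\tr N)=N_{11}$. Again the product of the initial terms is squarefree and involves no $X_{cc}$. Put $\Delta=\prod_{a\neq b}(X_{aa}-X_{bb})$. As $\tr F=0$, our sequence defines the scheme
\[[M,X]+[N,Y]=0,\qquad\tr N=0.\]
Over $\kappa[X][1/\Delta]$ there is a unipotent matrix which conjugates $X$ to its diagonal part $X_0$. Conjugating $M,N,Y$ by this matrix is a change of variables which replaces $X$ by $X_0$ in the equations. The off-diagonal equations then determine the off-diagonal entries of $M$. By Lemma \ref{crit} it remains to show that $\tr N$ and the $[N,Y]_{aa}$ for $a\geq2$ are a good sequence. Set to zero all off-diagonal entries of $N$ and $Y$ outside the first row and the first column. We obtain the forms
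\[\textstyle\sum_aN_{aa},\qquad N_{a1}Y_{1a}-Y_{a1}N_{1a}\quad(a\geq2)\]
in disjoint sets of variables, and we conclude by Lemma \ref{good} (iii) and (v).
\end{proof}

\begin{cor}\label{charzero}
Let $\kappa$ be of characteristic $0$. For a disjoint union of paths, with all $\lambda_i=\lambda_i'=1$, the entries of the $F^i$ are a good sequence.
\end{cor}
\begin{proof}
The equations are defined over $\Z$. By Proposition \ref{quadrics} (i) and Lemma \ref{good} (v) they define a strongly $F$-regular complete intersection modulo every prime. Hence they are a regular sequence over $\Q$ as well. A variety whose reductions are $F$-rational has rational singularities by \cite{Sm}.
\end{proof}

\section{The stack of $(\phi,\Gamma)$-modules}
Let $\Rcal$ be the Robba ring of $K$ with coefficients in $L$. We assume that $L$ receives all $d$ embeddings $\sigma$ of $K$, and we enlarge $L$ when necessary. Up to a unit, the period $t$ of the cyclotomic character is a product $\prod_\sigma t_\sigma$. For a tuple of integers $\bj=(j_\sigma)$ put $t^{\bj}=\prod_\sigma t_\sigma^{j_\sigma}$. We need the following facts, for which we refer to \cite{Liu} and \cite[6.2]{KPX}.
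\begin{itemize}
\item[(a)] The non-zero $(\phi,\Gamma)$-modules contained in $\Rcal[1/t]$ are the $t^{\bj}\Rcal$.
\item[(b)] The invariants of $\Rcal[1/t](j)$ are $L$ if $j=0$, and zero otherwise.
\item[(c)] The quotient $t^{\bj}\Rcal/t_\sigma t^{\bj}\Rcal$ has no cohomology if $j_\sigma\neq0$, and it has $h^1=1$ if $j_\sigma=0$.
\end{itemize}

\subsection{Lattices in irreducible modules}
We call $D\neq0$ \emph{irreducible} if it has no non-zero submodule of smaller rank, even after a finite extension of $L$. In contrast to Galois representations, there can be non-zero maps between non-isomorphic irreducible modules. Fix an irreducible $D$ and put $V=D[1/t]$. By a \emph{lattice} we mean a $(\phi,\Gamma)$-module $D'\subset V$ with $D'[1/t]=V$.

\begin{lem}\label{schur}
If $D'$ is irreducible, then every non-zero morphism $V\to D'[1/t]$ is an isomorphism. Moreover $\End(V)=L$, and $V\not\cong V(j)$ for $j\neq0$.
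\end{lem}
\begin{proof}
Such a morphism maps $D$ to some $t^{-j}D'$. By irreducibility it is injective and the ranks agree. Its determinant is invertible over $\Rcal[1/t]$ by (a). By (b) the characteristic polynomial of an endomorphism has coefficients in $L$. Subtracting a root, over an extension of $L$, gives an endomorphism which is not invertible, hence zero. The last claim follows from (b) by taking determinants.
\end{proof}

Put $H=\varinjlim_jH^1(t^{-j}\Rcal)$. By (c) and (\ref{euler}) we have $H=H^1(\Rcal)$, of dimension $d+1$. For lattices $D',D''$ the trace $D'^\vee\otimes D''\to\Rcal[1/t]$ induces a map
\[\tau:\Ext^1(D',D'')\longrightarrow H,\]
which is unchanged by composition with inclusions of lattices. Let $T(D',D'')$ be its image.

\begin{lem}\label{traces}
{\rm (i)} Any finite intersection of subspaces $T(D',D'')$ is non-zero.\\
{\rm (ii)} If $D''\not\subset tD'$, then $\dim T(D',D'')\geq2$.
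\end{lem}
\begin{proof}
Let $T_{\bj}\subset H$ be the image of $H^1(t^{\bj}\Rcal)$, and put $j_\sigma^+=\max(j_\sigma,0)$. The codimension of $T_{\bj}$ is at most $h^1(\Rcal/t^{\bj^+}\Rcal)$. By (c) and d\'evissage we obtain
\begin{equation}\label{dimT}
\dim T_{\bj}\geq 1+\#\{\sigma\mid j_\sigma\leq0\}.
\end{equation}
By (a) the trace gives an exact sequence
\[0\longrightarrow P\longrightarrow D'^\vee\otimes D''\longrightarrow t^{\bj}\Rcal\longrightarrow0\]
for some $\bj$. The module $P[1/t]$ is a direct summand of $V^\vee\otimes V$. Hence the dual $\Hom(P,\Rcal(1))$ of $H^2(P)$ embeds into $\Hom(V,V(1))$, which vanishes by Lemma \ref{schur}. It follows that $T(D',D'')=T_{\bj}$.

The $T_{\bj}$ are non-zero and decrease with $\bj$, which proves (i). If all $j_\sigma\geq1$, then every element of $D'^\vee$ maps $D''$ into $t\Rcal$, that is, $D''\subset tD'$. So (ii) follows from (\ref{dimT}).
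\end{proof}

\subsection{Rational singularities}
\begin{prop}\label{split}
If $D$ is a direct sum of irreducible modules, then $R_D$ has rational singularities.
\end{prop}
\begin{proof}
By Lemmas \ref{hull} and \ref{good} (i) it suffices to show that the coordinates of $\alpha\mapsto\alpha^2$ are a good sequence. Consider the quiver whose vertices are the isomorphism classes of the modules $D'[1/t]$, for $D'$ one of the summands, with an arrow from $V$ to $V(1)$ whenever both occur. By Lemma \ref{schur} it is a disjoint union of paths. By duality, $\Ext^2$ between two summands vanishes unless their classes are joined by an arrow.

We treat each path separately. Write its summands as $D_{i,a}(i)$ with $1\leq a\leq m_i$, where the $D_{i,a}$ are lattices in one module $V$. The space $\Ext^2(D_{i,b},D_{i+1,a}(1))$ is dual to $\Hom(D_{i+1,a},D_{i,b})$. So it vanishes unless there is an inclusion $\iota:D_{i+1,a}\subset D_{i,b}$, and in that case $\beta\mapsto\Tr(\beta\iota)$ identifies it with $L$.

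The relation $D''\subset tD'$ is a strict partial order on lattices. Hence we can number the summands such that $D_{i,c}\not\subset tD_{i,b}$ for $c\leq b$. By Lemma \ref{traces} there is $u\neq0$ lying in all $T(D_{i,b},D_{i,c})$, and these spaces are larger than $Lu$ for $c\leq b$. As $L$ is infinite, there is a linear form $\nu$ on $H$ which kills $u$ but none of the $T(D_{i,b},D_{i,c})$ with $c\leq b$. Let $\nu'$ be a linear form with $\nu'(u)=1$. Then we find classes $\xi^i_{cb}$, for $c\leq b$, and $\eta^i_{cb}$, for all $c,b$, in $\Ext^1(D_{i,b},D_{i,c})$ such that
\[(\nu,\nu')(\tau\xi^i_{cb})=(1,0),\qquad(\nu,\nu')(\tau\eta^i_{cb})=(0,1).\]
By duality we define $\xi'^{\,i}_{ac},\eta'^{\,i}_{ac}\in\Ext^1(D_{i,c},D_{i+1,a}(1))$ through
\[\Tr(\xi'^{\,i}_{ac}\,e)=\nu(\tau e),\qquad\Tr(\eta'^{\,i}_{ac}\,e)=\nu'(\tau e)\qquad\text{for all}\ e\in\Ext^1(D_{i+1,a},D_{i,c}).\]
Let $\iota:D_{i+1,a}\subset D_{i,b}$. For $e\in\Ext^1(D_{i,b},D_{i,c})$ and $e'\in\Ext^1(D_{i+1,c},D_{i+1,a})$ we obtain, using (\ref{cyc}),
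\[\Tr(\xi'^{\,i}_{ac}\,e\,\iota)=\nu(\tau e),\qquad\Tr(e'\,\xi'^{\,i}_{cb}\,\iota)=-\Tr(\xi'^{\,i}_{cb}\,\iota\,e')=-\nu(\tau e'),\]
and likewise for $\eta'$ and $\nu'$. Now substitute
\[\alpha=\sum_{i,a,b}\big(X^i_{ab}\,\xi^i_{ab}+Y^i_{ab}\,\eta^i_{ab}+M^i_{ab}\,\xi'^{\,i}_{ab}+N^i_{ab}\,\eta'^{\,i}_{ab}\big),\]
summed over all paths. The formulas above show that the coordinate of $\alpha^2$ belonging to $\iota:D_{i+1,a}\subset D_{i,b}$ is the entry $F^i_{ab}$ of (\ref{model}), with $\lambda_i=\lambda'_i=1$. So the coordinates of $\alpha^2$ pull back to a subsequence of the sequence in Corollary \ref{charzero}. We conclude by Lemma \ref{good} (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main1}$]
By \cite{Mi} the stack $\Xfrak_n$ is a rigid analytic Artin stack. Let $U\to\Xfrak_n$ be a smooth surjection from a rigid space. The completed local ring of $U$ at a classical point with image $D$ is a power series ring over $R_D$. Hence the two assertions of the theorem are equivalent.

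Let $D$ be arbitrary. After enlarging $L$ it has a filtration by saturated submodules with irreducible graded pieces. Split the filtration over $\Rcal$, and conjugate the action of $\phi$ and $\Gamma$ by the automorphism which is $s^{-j}$ on the $j$-th piece. This defines a family over the closed unit disc $\mathbb{B}$ with coordinate $s$. Its fiber at $0$ is $\gr D$, and all other classical fibers are scalar extensions of $D$.

There is an affinoid $Z$, smooth over $\mathbb{B}$, with a classical point $z$ above $0$, such that $Z\to\Xfrak_n$ lifts to a map into an affinoid $U'\subset U$. The locus in $U'$ where the singularities are rational is Zariski open. By Proposition \ref{split} its preimage in $Z$ contains $z$. As $s$ is a non-zero divisor on $Z$, the preimage also contains a classical point with $s\neq0$. Hence $R_D$ has rational singularities.
\end{proof}

We recall the ring $A^{\rm gen}$ of \cite[3.1]{BIP}, see also \cite{WE}. It is of finite type over $R^{\rm ps}_{\rhobar}$, and it parametrizes framed families of representations whose pseudo-character deforms that of $\rhobar$. Its completions at points valued in finite extensions of $k$ or of $\Q_p$ are, after extension of scalars, the framed deformation rings of the corresponding representations (cf. \cite[Section 3]{BIP}).

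\begin{proof}[Proof of Corollary $\ref{maincor}$]
The completion of $R^\square_{\rhobar}[1/p]$ or of $A^{\rm gen}[1/p]$ at a maximal ideal is the framed deformation ring of a $p$-adic representation $\rho$, see \cite[2.3]{Ki} for the first ring. Extensions of \'etale $(\phi,\Gamma)$-modules are \'etale, so $\rho$ and its $(\phi,\Gamma)$-module have the same deformations. By Theorem \ref{main1} both rings have rational singularities. By \cite[Theorem 2.20]{WE} the ring $R^{\rm ps}_{\rhobar}[1/p]$ is the ring of $\GL_n$-invariants in $A^{\rm gen}[1/p]$, hence a direct summand. It has rational singularities by Boutot's theorem, in the form \cite[Theorem C]{Mu}.
\end{proof}

\section{Deformation rings in characteristic $p$}
Let $\zeta$ generate $\mu_{p^\infty}(K)$. For a family $\rho$ over a $k$-algebra put $\delta=\det\rho(\Art\zeta)-1$. Then $\delta$ is nilpotent, and $R^{\square,\chi}_{\rhobar}/\varpi=R^\square_{\rhobar}/(\varpi,\delta)$ is a power series ring over $R_{\rhobar}/(\delta)$.

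In 5.1 and 5.2 we assume that $K\neq\Q_2,\Q_3$ and that $\rhobar$ is semisimple. We enlarge $k$ whenever necessary, and write $\rhobar=\bigoplus_i\rho_i^{\oplus m_i}$ with pairwise non-isomorphic absolutely irreducible $\rho_i$. Then
\[\Ext^\ast(\rhobar,\rhobar)=\bigoplus_{i,j}\Ext^\ast(\rho_i,\rho_j)\otimes\Mat_{m_j\times m_i}(k)\]
as algebras. By duality $\Ext^2(\rho_i,\rho_j)$ is one dimensional if $\rho_j\cong\rho_i(1)$, and zero otherwise.

\subsection{Fields not containing $\mu_p$}
\begin{prop}\label{nomu}
If $\mu_p\not\subset K$, then the coordinates of $\alpha\mapsto\alpha^2$ are a good sequence.
\end{prop}
\begin{proof}
Note that $p$ is odd. Draw an arrow $i\to j$ if $\rho_j\cong\rho_i(1)$. By Lemma \ref{good} (iii) and (v) we may assume that this quiver is connected and has an arrow. So it is a path or a cycle, and $\rho_i=W(i)$ for $0\leq i<\ell$. Put $r=\dim W$ and $E=\Ext^1(W,W)$. The space $E'=\Ext^1(W,W(1))$ is dual to $E$, and $\dim E\geq dr^2+1$ by (\ref{euler}). In each case we pull back to one of the sequences of Proposition \ref{quadrics}.

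\emph{Paths.} Choose a basis $\xi,\eta,\dots$ of $E$, with dual basis $\xi',\eta',\dots$ of $E'$, and substitute
\begin{equation}\label{subst}
\alpha=\sum_i\big(\xi\otimes X^i+\eta\otimes Y^i+\xi'\otimes M^i+\eta'\otimes N^i\big).
\end{equation}
By (\ref{cyc}) the components of $\alpha^2$ are the $F^i$ with $\lambda_i=\lambda'_i=1$. This is case (i).

For a cycle fix an isomorphism $\theta:W(\ell)\to W$. Viewed as a matrix, $\theta^{p-1}$ is scalar by Schur's lemma. Hence $\Theta(e)=\theta^{-1}e\theta$ defines a diagonalizable automorphism of the representation $\ad W$, and of $E$.

\emph{Cycles of length $\ell\geq2$.} Take the basis of $E$ to consist of eigenvectors, say $\Theta\xi=\lambda\xi$ and $\Theta\eta=\lambda'\eta$. For the arrow $\ell-1\to0$ we use $\theta\xi'$ and $\theta\eta'$ in (\ref{subst}), and we identify the corresponding $\Ext^2$ with $k$ by $\beta\mapsto\Tr(\theta^{-1}\beta)$. We again obtain the $F^i$, now with the scalars $\lambda,\lambda'$ on the last arrow. To reach case (ii) we add $(ze+z'e')\otimes\unit$ to $\alpha$, where $e,e'$ are chosen as follows.

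If $\ell\geq3$, take $e\in\Ext^1(\rho_0,\rho_2)$ and $e'\in\Ext^1(\rho_2,\rho_1)$ with $\Tr(e'e)=1$. This is possible by (\ref{euler}). A product of $e$ or $e'$ with a class in (\ref{subst}) shifts the index $i$ by $2$, $3$, $-1$ or $0$. None of these is $1$ modulo $\ell$, so the product vanishes. If $\ell=2$, then $\dim E\geq3$: otherwise $d=r=1$ and $\omega^2=1$, so $K=\Q_3$. Take for $e\in\Ext^1(\rho_0,\rho_0)$ a third vector of the eigenbasis, and for $e'\in\Ext^1(\rho_0,\rho_1)$ the dual basis vector. In both cases the only effect on $\alpha^2$ is to add $zz'$ to $F^0_{11}$.

\emph{Loops.} Here $\alpha^2$ is computed by the non-degenerate bilinear form $B(e,e')=\Tr(\theta^{-1}ee')$ on $E$. By (\ref{cyc}) it satisfies
\[B(e',e)=-B(e,\Theta e').\]
In particular $B$ is $\Theta$-invariant. So it pairs the eigenspaces $E_\lambda$ and $E_{1/\lambda}$ perfectly, other pairs of eigenspaces are orthogonal, and it is symmetric on $E_{-1}$.

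As $\omega\neq1$, the matrix $\theta$ is not scalar. Hence $r\geq2$ and the centralizer of $\theta$ has codimension at least $2r-2$ in $\ad W$. By (\ref{euler}) the space $\bigoplus_{\lambda\neq1}E_\lambda$ has dimension at least $d(2r-2)$. This is at least $4$: otherwise $d=1$ and $r=2$, and taking determinants in $W\cong W(1)$ gives $\omega^2=1$, so $K=\Q_3$. Therefore there are $\lambda,\lambda'\neq1$ and eigenvectors $\xi,\xi',\eta,\eta'$ on which the only non-zero values of $B$ are
\[B(\xi',\xi)=B(\eta',\eta)=1,\qquad B(\xi,\xi')=-\lambda,\qquad B(\eta,\eta')=-\lambda'.\]
The substitution (\ref{subst}) gives case (iii).
\end{proof}

\subsection{Fields containing $\mu_p$}
Assume now that $\mu_p\subset K$. As $K\neq\Q_2$ we have $d\geq2$. Fix an identification $\mu_p=\F_p$. In this case one of the relations has to be replaced by $\delta$, and we first determine the lowest degree form of $\delta$. We lift $\delta$ to the ring $S$ of Lemma \ref{hull}.

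The space $E_i=\Ext^1(\rho_i,\rho_i)$ has dimension $d(\dim\rho_i)^2+2\geq4$. It carries the non-degenerate form $B(e,e')=\Tr(ee')=-B(e',e)$. Let $u:G_K\to\F_p$ be the Kummer class of $\zeta$, which is non-zero. By local class field theory
\begin{equation}\label{recip}
\psi(\Art\zeta)=\pm\Tr(u\cup\psi)\qquad\text{for}\ \psi\in H^1(G_K,k).
\end{equation}
Put $u_i=u\cdot{\rm id}\in E_i$. The linear term of $\delta$ is $\alpha\mapsto(\tr\alpha)(\Art\zeta)$. Its value on $e\otimes A$ with $e\in E_i$ is $\pm B(u_i,e)\tr A$, and it vanishes on the other summands.

\begin{lem}\label{det}
For a suitable index, which we call $0$, one of the following holds.\\
{\rm (A)} We have $u_0\neq0$ and $B(u_0,u_0)=0$.\\
{\rm (B)} There is a subspace $U\subset E_0$, non-degenerate for $B$ and with $\dim U^\perp\geq4$, such that the lowest degree form of $\delta$ restricts to a good form on $U\otimes\unit$.
\end{lem}
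\begin{proof}
Assume that $B(u_0,u_0)\neq0$ for some index. Then $p=2$ and the Hilbert symbol $(\zeta,\zeta)=(\zeta,-1)$ is non-trivial. So $-1$ is not a square, $\zeta=-1$, and $d$ is odd because $(-1,-1)=(-1)^d$. Hence $\dim E_0\geq5$, and (B) holds with $U=ku_0$.

It remains to treat the case that all $u_i$ vanish. Then $\delta$ has no linear term, and there are $\theta_i\in\ad\rho_i$ with $g\theta_i=\theta_i+u(g)$ for $g\in G_K$. Choose any index $0$. The matrix $\theta_0^p-\theta_0$ is invariant, hence scalar, and after adding a scalar to $\theta_0$ it is zero. So $\theta_0$ is diagonalizable with $p$ eigenspaces, which $G_K$ permutes transitively. Write $\ad\rho_0=P_0\oplus P_1$, where $P_0$ is the kernel and $P_1$ the image of the equivariant map $[\theta_0,-]$. These summands are orthogonal for the trace form, and both have dimension at least $2$. Put $U=H^1(P_1)$, so that $U^\perp=H^1(P_0)$. By (\ref{euler}) both have dimension at least $4$.

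We compute the polar form of the quadratic term of $\delta$ on $U\otimes\unit$. Represent two elements by cocycles $\alpha,\beta$ with values in $P_1\otimes\unit$. These values have trace zero. Since $\alpha\beta+\beta\alpha=0$ in $\Ext^2$, the homomorphism $S\to k[x,y]/(x^2,y^2)$ given by $x\alpha+y\beta$ factors through $R_{\rhobar}$. The corresponding deformation can be written as $(1+x\alpha+y\beta+xy\gamma)\rhobar$, where
\[\gamma(gh)=\gamma(g)+g\gamma(h)+\alpha(g)\cdot g\beta(h)+\beta(g)\cdot g\alpha(h).\]
Put $\epsilon(g)=\gamma(g)-\beta(g)\alpha(g)$ and $\psi=\tr\epsilon$. The determinant of the deformation is $(1+xy\psi)\det\rhobar$. So the polar form has the value $\psi(\Art\zeta)$ at $(\alpha,\beta)$. Further
\[\epsilon(gh)=\epsilon(g)+g\epsilon(h)+[\alpha(g),g\beta(h)].\]
Let $\theta\in\ad\rhobar$ be the direct sum of the $\theta_i$, and $c(g)=\tr(\theta\epsilon(g))$. As $g^{-1}\theta=\theta-u(g)$ we obtain
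\[c(g)+c(h)-c(gh)=u(g)\psi(h)-\tr\big([\theta,\alpha(g)]\cdot g\beta(h)\big).\]
By (\ref{recip}) the polar form is therefore $\pm B([\theta_0,\alpha],\beta)$, which is non-degenerate on $U$. As $\dim U\geq4$, the quadratic term of $\delta$ restricts to $x_1x_2+x_3x_4$ on a subspace, after enlarging $k$. Hence (B) holds.
\end{proof}

We index the relations of Lemma \ref{hull} as $f^i_{ab}$, according to $\Ext^2(\rhobar,\rhobar)=\bigoplus_i\Mat_{m_i\times m_i}(k)$. Let $f'$ be the sequence obtained by replacing $f^0_{11}$ with $\delta$.

\begin{prop}\label{withmu}
The quadratic terms of the $f^i_{ab}$ with $(i,a,b)\neq(0,1,1)$, together with the lowest degree form of $\delta$, are a good sequence. Moreover $R_{\rhobar}/(\delta)=S/(f')$.
\end{prop}
\begin{proof}
Call $(\xi,\xi',\eta,\eta')$ a \emph{frame} if the planes $\langle\xi,\xi'\rangle$ and $\langle\eta,\eta'\rangle$ are orthogonal and
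\[B(\xi',\xi)=B(\eta',\eta)=1,\qquad B(\xi,\xi)=B(\eta,\eta)=0.\]
After enlarging $k$, every non-degenerate subspace of dimension at least $4$ contains a frame, and $\eta$ can be any non-zero isotropic vector in it. Choose a frame in every $E_i$. In case (A) of Lemma \ref{det} we require $\eta_0=u_0$ and put $U=0$. In case (B) we require the frame in $E_0$ to lie in $U^\perp$.

For $i\neq0$ the space $\Ext^1(\rho_i,\rho_0)$ has dimension at least $d\geq2$. Choose $e_{i1},e_{i2}$ in it, and $e'_{i1},e'_{i2}\in\Ext^1(\rho_0,\rho_i)$ dual to them. With new variables $v_{ij},v'_{ij}$ and with $z\in U$ we substitute
\begin{align*}
\alpha={}&\sum_i\big(\xi_i\otimes X^i+\eta_i\otimes Y^i+\xi'_i\otimes M^i+\eta'_i\otimes N^i\big)\\
&+\sum_{i\neq0}\ \sum_{j=1,2}\big(v_{ij}e_{ij}+v'_{ij}e'_{ij}\big)\otimes\unit+z\otimes\unit.
\end{align*}
The $i$-th component of $\alpha^2$ becomes
\[[M^i,X^i]+[N^i,Y^i]+B(\xi_i',\xi_i')(M^i)^2+B(\eta_i',\eta_i')(N^i)^2+g_i\,\unit,\]
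where $g_i=v_{i1}v'_{i1}+v_{i2}v'_{i2}$ for $i\neq0$, and $g_0$ is a form in $v,v',z$.

Give weight $1$ to the entries of $X^i,Y^i$ and weight $-1$ to those of $M^i,N^i$, and add $3$ to these weights for $i=0$. Give weight $5$ to $v,v'$ and weight $6$ to the coordinates of $z$. The parts of highest weight of our forms are:
\begin{itemize}
\item for every $i$, the entries of $[M^i,X^i]+[N^i,Y^i]$ in the positions other than $(1,1)$;
\item for every $i\neq0$, the form $g_i$;
\item in case (A) the form $\pm\tr N^0$, and in case (B) a good form in $z$.
\end{itemize}
The first claim now follows from Proposition \ref{quadrics} (iv) and Lemma \ref{good} (ii)--(v).

By Lemma \ref{good} (i) the ring $S/(f')$ is a domain of dimension $h^1(\ad\rhobar)-h^2(\ad\rhobar)$. It surjects onto $R_{\rhobar}/(\delta)$. The latter ring has at least this dimension, by Lemma \ref{hull} and since $\delta$ is nilpotent. Hence the surjection is an isomorphism.
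\end{proof}

\begin{proof}[Proof of Theorem $\ref{main3}$]
Apply Lemma \ref{good} (i) to the presentation given by Lemma \ref{hull} and Proposition \ref{nomu} if $\mu_p\not\subset K$, and to the presentation in Proposition \ref{withmu} otherwise. If $\delta$ has a linear term, we use it to eliminate one variable. Finally a complete intersection of $h$ quadrics has degree $2^h$.
\end{proof}

\subsection{Arbitrary residual representations}
\begin{proof}[Proof of Theorem $\ref{main2}$]
The scheme $Z=\Spec A^{\rm gen}/(\varpi,\delta)$ is $F$-finite, so its strongly $F$-regular locus $Z'$ is open. Choose a basis adapted to a composition series of $\rhobar$. Conjugating by a cocharacter, as in the proof of Theorem \ref{main1}, we obtain a representation $\rho_s:G_K\to\GL_n(k[s])$ with finite image and constant pseudo-character. Its fiber at $0$ is the semisimplification of $\rhobar$, and its other fibers are conjugate to $\rhobar$. It defines a morphism $\mathbb{A}^1_k\to Z$. By Propositions \ref{nomu} and \ref{withmu} and Lemma \ref{good} (i) the origin maps to $Z'$. Hence so does some other closed point. After a finite extension of $k$, the completed local ring of $Z$ at its image is isomorphic to $R^{\square,\chi}_{\rhobar}/\varpi$.
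\end{proof}

The two examples below show the limits of Theorem \ref{main3}.
\begin{expl}\label{exQ3}
Let $K=\Q_3$ and $\rhobar=1\oplus\omega$. The space $\Ext^1(\rhobar,\rhobar)$ has dimension $8$, and (\ref{subst}) parametrizes all of it. The quadratic terms of the two relations are
\[M^0(X^0-X^1)+N^0(Y^0-Y^1),\qquad M^1(X^1-X^0)+N^1(Y^1-Y^0).\]
They are a regular sequence, so they cut out the tangent cone. This cone has degree $4$ and has the linear space $X^0=X^1$, $Y^0=Y^1$ as a component. So it is not integral, although $R^\square_{\rhobar}/\varpi$ is normal by \cite{BIP}.
\end{expl}

\begin{expl}\label{exnonss}
Let $K=\Q_p$ with $p\geq5$. Put $W=\bigoplus_{j\bmod p-1}\omega^j\otimes H^1(\omega^j)^\ast$, and let
\[0\longrightarrow W\longrightarrow\rhobar\overset{\pi}{\longrightarrow}k\longrightarrow0\]
be the universal extension, which has dimension $p+2$. The connecting map $H^1(k(1))\to H^2(W(1))$ is injective by Tate duality. So every class in $H^1(\rhobar(1))$ comes from $H^1(W(1))$, and hence is a pushout of the universal extension. Therefore the pullback $\Ext^1(k,\rhobar(1))\to\Ext^1(\rhobar,\rhobar(1))$ along $\pi$ is zero. By duality $\pi\alpha=0$ for all $\alpha\in\Ext^1(\rhobar,\rhobar)$.

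Choose an embedding $\iota:k\to W(1)\subset\rhobar(1)$. Then $\iota\pi\neq0$, but $\Tr(\iota\pi\alpha^2)$ vanishes identically. So the quadratic terms of the relations span a space of dimension less than $h^2(\ad\rhobar)$. By \cite[Theorem 1.1]{BIP} the ideal of relations has height $h^2(\ad\rhobar)$. Hence the tangent cone is not cut out by quadrics.
\end{expl}

\begin{thebibliography}{EGH}

\bibitem[AL]{AL}
I. Aberbach, G. Leuschke,
\emph{The $F$-signature and strong $F$-regularity},
Math. Res. Lett. {\bf 10} (2003), 51--56.

\bibitem[AA]{AA}
A. Aizenbud, N. Avni,
\emph{Representation growth and rational singularities of the moduli space of local systems},
Invent. Math. {\bf 204} (2016), 245--316.

\bibitem[BIP]{BIP}
G. B\"ockle, A. Iyengar, V. Pa\v{s}k\=unas,
\emph{On local Galois deformation rings},
Forum Math. Pi {\bf 11} (2023), e30.

\bibitem[BJ]{BJ}
G. B\"ockle, A.-K. Juschka,
\emph{Irreducibility of versal deformation rings in the $(p,p)$-case for $2$-dimensional representations},
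J. Algebra {\bf 444} (2015), 81--123.

\bibitem[Bu]{Bu}
N. Budur,
\emph{Rational singularities, quiver moment maps, and representations of surface groups},
arXiv:1809.05180.

\bibitem[El]{El}
R. Elkik,
\emph{Singularit\'es rationnelles et d\'eformations},
Invent. Math. {\bf 47} (1978), 139--147.

\bibitem[EGH]{EGH}
M. Emerton, T. Gee, E. Hellmann,
\emph{An introduction to the categorical $p$-adic Langlands program},
arXiv:2210.01404.

\bibitem[Fe]{Fe}
R. Fedder,
\emph{$F$-purity and rational singularity},
Trans. Amer. Math. Soc. {\bf 278} (1983), 461--480.

\bibitem[Gl]{Gl}
D. Glassbrenner,
\emph{Strong $F$-regularity in images of regular rings},
Proc. Amer. Math. Soc. {\bf 124} (1996), 345--353.

\bibitem[HH]{HH}
M. Hochster, C. Huneke,
\emph{Tight closure and strong $F$-regularity},
M\'em. Soc. Math. France {\bf 38} (1989), 119--133.

\bibitem[KPX]{KPX}
K. Kedlaya, J. Pottharst, L. Xiao,
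\emph{Cohomology of arithmetic families of $(\phi,\Gamma)$-modules},
J. Amer. Math. Soc. {\bf 27} (2014), 1043--1115.

\bibitem[Ki]{Ki}
M. Kisin,
\emph{Moduli of finite flat group schemes, and modularity},
Ann. of Math. {\bf 170} (2009), 1085--1180.

\bibitem[Kn]{Kn}
A. Knutson,
\emph{Some schemes related to the commuting variety},
J. Algebraic Geom. {\bf 14} (2005), 283--294.

\bibitem[Liu]{Liu}
R. Liu,
\emph{Cohomology and duality for $(\phi,\Gamma)$-modules over the Robba ring},
Int. Math. Res. Not. (2008), no. 3.

\bibitem[Ma]{Ma}
B. Mazur,
\emph{Deforming Galois representations},
in: Galois groups over $\Q$, MSRI Publ. {\bf 16}, Springer 1989, 385--437.

\bibitem[Mi]{Mi}
Y. Mikami,
\emph{Geometric properties of the analytic Emerton--Gee stack},
preprint 2026, arXiv:2610.38115.

\bibitem[Mu]{Mu}
T. Murayama,
\emph{Relative vanishing theorems for $\mathbf{Q}$-schemes},
arXiv:2101.10397.

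\bibitem[PQ]{PQ}
V. Pa\v{s}k\=unas, J. Quast,
\emph{On local Galois deformation rings: generalised reductive groups},
arXiv:2404.14622.

\bibitem[Sm]{Sm}
K. Smith,
\emph{$F$-rational rings have rational singularities},
Amer. J. Math. {\bf 119} (1997), 159--180.

\bibitem[St]{St}
V. Strassen,
\emph{Relative bilinear complexity and matrix multiplication},
J. Reine Angew. Math. {\bf 375/376} (1987), 406--443.

\bibitem[Ve]{Ve}
T. Vernet,
\emph{Rational singularities for moment maps of totally negative quivers},
arXiv:2209.14791.

\bibitem[WE]{WE}
C. Wang-Erickson,
\emph{Algebraic families of Galois representations and potentially semi-stable pseudodeformation rings},
Math. Ann. {\bf 371} (2018), 1615--1681.

\end{thebibliography}
\end{document}
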